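\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\newcommand{\adeg}{\widehat{\deg}\,}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lead}{lead}
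\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Combs of origami curves are exceptional\\ in genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We call a Teichm\"uller curve in the moduli space $M_g$ a comb if infinitely
many origami curves cross it. Herrlich and Schmith\"usen found the first
example, in genus 3. We show that it is atypical: in every stratum of genus
at least 3, the origamis that generate combs lie in finitely many proper
affine invariant submanifolds. In genus 2, by contrast, the Teichm\"uller
curve of an abelian differential is a comb exactly when it is an origami
curve.\\
Both results rest on a finiteness theorem for Teichm\"uller curves with large
monodromy. Its main ingredient is a bound for the height of an intersection
point that is logarithmic in the degree of the point.
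\end{abstract}

An {\it origami} is a covering of a torus with a single branch point. As the
complex structure of the torus varies, the covering surface traces out an
algebraic curve in $M_g$, called an origami curve. These curves are dense in
$M_g$, and one would like to know how they lie relative to each other. Two
curves in a space of dimension $3g-3$ have no reason to meet. Nevertheless,
Herrlich and Schmith\"usen \cite{HS1,HS2} found an origami curve in $M_3$
that is crossed by infinitely many others, and named the configuration a
comb. The surfaces on their curve cover a second elliptic curve. All branch
points of this covering are determined by one of them, and that one is a
torsion point infinitely often.\\[2mm]
Origami curves can also cross by accident, when an elliptic factor appears in
the Jacobian of a single fiber. Our main result, Theorem~\ref{main}, says
that this happens only finitely often on a Teichm\"uller curve that has large
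monodromy and satisfies a condition on its cusps. Among such curves we
determine the combs completely. As a consequence (Theorem~\ref{combs}),
{\it in each stratum of genus $g\ge3$, an origami curve that lies outside a
fixed finite union of proper affine invariant submanifolds meets only
finitely many other origami curves.} In genus 2 every origami curve is a
comb, and no other Teichm\"uller curve of an abelian differential
is.\\[2mm]
These are statements on unlikely intersections. For $g\ge4$ the generic case
is predicted by the Zilber--Pink conjecture for abelian varieties; the height
bounds needed there were obtained by Daw and Orr \cite{DO} for families with
a completely degenerate fiber. In genus 2 and 3, accidental elliptic factors
occur in a dense set of fibers, so the position of the branch points has to
be used. We show that it keeps the zeros of an origami differential apart at
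every place, which bounds their height from above. The geometry of the
Teichm\"uller curve bounds the same height from below, and the two bounds are
compatible only for points of small height.\\[2mm]
Playing two heights against each other in this way goes back to Habegger
\cite{Ha}. Our $p$-adic estimate uses the different function of \cite{CTT},
and the relations between $G$-functions at the cusps follow Andr\'e \cite{An}
and \cite{DO}. The last step is the counting method of Pila and Zannier,
which Klingler and Lerer \cite{KL} brought to strata of differentials. We do
not classify all combs: curves with small monodromy, among them the curve of
\cite{HS1}, remain outside our criterion. Nor do we treat quadratic
differentials that are not squares.\\[2mm]
Section~\ref{curves} recalls what we need on Teichm\"uller curves. In
Section~\ref{statement} we state the main result and derive the description
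of combs from it. Section~\ref{local} contains the $p$-adic estimates and
Section~\ref{height} the height bound. The proof is completed in
Section~\ref{count}.

\section{Teichm\"uller curves and their cusps}\label{curves}

In this section we fix notation and single out the Teichm\"uller curves to
which our method applies.

\subsection{The family over a Teichm\"uller curve}

Let $(X,\omega)$ be a translation surface of genus $g\ge2$ whose Veech group
is a lattice, and let $m_1,\dots,m_s$ be the orders of the zeros of $\omega$.
Throughout, a {\it Teichm\"uller curve} is the image in $M_g$ of the
Teichm\"uller disk of such a surface. We replace it by a sufficiently high
finite cover $C=\mathbb H/\Gamma$ with smooth completion $\bar C$. Then one
has the following objects, all defined over a number field $K$; see
\cite{Mo,Mc,CM}.
\begin{itemize}
\item A family $f:\cX\to\bar C$ of stable curves $X_t$, smooth over $C$. We
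write $\Omega$ for its relative dualizing sheaf and $\cF=f_*\Omega$ for the
Hodge bundle.
\item A line bundle $\cL\subset\cF$ of positive degree, whose fiber is
spanned by the generating form $\omega_t$.
\item Disjoint sections $z_1,\dots,z_s$, given by the zeros of $\omega_t$.
They avoid the nodes, and
\begin{equation}\label{canonical}
\Omega\cong f^*\cL\,\Big(\sum m_iz_i\Big),\qquad
(z_i^*\Omega)^{\otimes(m_i+1)}\cong\cL .
\end{equation}
\end{itemize}
We may also assume that the Zariski closure $G$ of the monodromy group on
$H^1(X,\RR)$ is connected. We enlarge $K$ whenever convenient.

The nodes $e$ of the fiber over a cusp $\fc$ correspond to the cylinders in a
periodic direction. Let $\gamma_e$ be the core curve, and let $uw=x^{\nu_e}$
be a local equation of $\cX$ at $e$, where $x$ is a parameter at $\fc$. We
put $\delta_\fc=\sum_e\nu_e$. The logarithm $N_\fc$ of the local monodromy is
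given, up to sign, by
\begin{equation}\label{logmon}
\langle N_\fc\,\xi,\zeta\rangle=\sum_e\nu_e\,\xi(\gamma_e)\,\zeta(\gamma_e).
\end{equation}

\subsection{Admissible curves}

\begin{defn}
{\bf a)} $C$ has {\em full monodromy} if $G=\prod_i\Sp(V_i)$ for some
orthogonal decomposition $H^1(X,\RR)=\bigoplus_iV_i$.\\[1mm]
{\bf b)} In this case a cusp $\fc$ is called {\em partial} if $N_\fc$
vanishes on one of the $V_i$, and we put
\[\mu(C)=\frac1{\deg\cL}\sum_{\fc\ \mathrm{partial}}\delta_\fc .\]
{\bf c)} $C$ is {\em admissible} if it has full monodromy and
$\mu(C)<(2g-2)^{-3}$.
\end{defn}

These notions do not depend on the choice of $\Gamma$. Full monodromy is the
rule, by the following result of Eskin, Filip and Wright
\cite[Thms.~1.1--1.3, Cor.~1.4]{EFW}.

\begin{known}\label{hull}
Every connected component of a stratum of genus $g$ contains a finite union
of proper affine invariant submanifolds outside of which all closed orbits
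have $G=\Sp_2\times\Sp_{2g-2}$.
\end{known}

\begin{prop}\label{admissible}
{\bf a)} In each connected component of a stratum of genus $g\ge2$, all
origamis outside a finite union of proper affine invariant submanifolds
generate admissible curves with $G=\Sp_2\times\Sp_{2g-2}$.\\[1mm]
{\bf b)} A Teichm\"uller curve in $M_2$ that is not an origami curve is
admissible, and none of its $V_i$ is defined over $\QQ$.
\end{prop}

\begin{proof}
a) Let $E_0=\CC/(\ZZ+\ZZ\tau)$ be the torus defined by the absolute periods
of $\omega$, and let $d$ be the degree of $X\to E_0$. Torus coverings of
bounded degree form finitely many affine invariant submanifolds of rank one.
By Theorem~\ref{hull} it is therefore enough to show $\mu(C)\le12/d$ when
$G=\Sp_2\times\Sp_{2g-2}$.

The operator $N_\fc$ never vanishes on $H^1(E_0)$. At a partial cusp it thus
has rank one, so the dual graph of the fiber has first Betti number one. It
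has no separating edge, hence it is a cycle. Make the cylinders horizontal.
They are homologous, and their heights add up to $\im\tau$, because the
imaginary parts of the periods factor through the homology of the graph.
Since the area is $d\im\tau$, their common circumference is $d$, and their
moduli add up to $\im\tau/d$. So $d\cdot\delta_\fc$ is the order of the pole
of $j(E_0)$ at $\fc$. These orders add up to $12\deg\cL$.\\[1mm]
b) Here the trace field is quadratic and $H^1(X,\RR)$ is the sum of two
Galois conjugate planes \cite{Mo}. The group $G$ maps onto $\Sp_2$ on each of
them. The two representations have different traces on every subgroup of
finite index, so $G=\Sp_2\times\Sp_2$. As $N_\fc$ is rational and not zero,
no cusp is partial.
\end{proof}

\section{Combs}\label{statement}

In this section we separate the two ways in which an origami curve can cross
$C$, and we state the main results.

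\begin{defn}
{\bf a)} $C$ is a {\em comb} if its image in $M_g$ meets infinitely many
origami curves.\\[1mm]
{\bf b)} A {\em crossing} is a pair $(t,\alpha)$, where
$t\in C(\bar\QQ)$ and $\alpha$ is the pullback of a nonzero holomorphic form
under an origami $X_t\to E$. We consider $\alpha$ up to scalars and require
that it is not proportional to $\omega_t$.\\[1mm]
{\bf c)} The crossing is {\em persistent} if the plane spanned by
$\re\alpha$ and $\im\alpha$ in $H^1(X_t,\RR)$ is invariant under $G$, and
{\em accidental} otherwise.
\end{defn}

\begin{lemma}\label{branches}
Each origami curve is generated by only finitely many crossings. The curve
$C$ is a comb if and only if it has infinitely many crossings.
\end{lemma}

\begin{proof}
Pass to a level cover of $M_g$ and consider the preimage of the union of $C$
and a given origami curve. A Teichm\"uller disk through a point determines
its differential up to a scalar. So a crossing that generates the given curve
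corresponds to a point where two different branches of this algebraic curve
meet. There are finitely many such points and branches. Conversely, every
other origami curve that meets $C$ yields a crossing, since both curves are
defined over $\bar\QQ$.
\end{proof}

The plane of a persistent crossing is rational and invariant. It therefore
comes from an {\it elliptic factor}, i.\,e.\ a family of coverings
$\cX\to\cE$ of elliptic curves over $C$. We always exclude the factor given
by $\omega$ itself. After a finite base change the branch points become
sections of $\cE$. We write $\rho(\cE)$ for the rank of the group generated
by their differences.

\begin{lemma}\label{persistent}
One has $\rho(\cE)\ge1$. If $\rho(\cE)=1$, then $\cE$ gives infinitely many
crossings. If $\rho(\cE)\ge2$ and $\cE$ is not isotrivial, it gives finitely
many.
\end{lemma}

\begin{proof}
The crossings given by $\cE$ are the points at which all the differences
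become torsion. For $\rho=0$ every algebraic point would be a crossing with a
bounded number of squares, contrary to Lemma~\ref{branches}. A section of
infinite order of a non-isotrivial family is torsion at infinitely many
points \cite[Ch.~3]{Za}. If $\cE$ is constant and $\rho=1$, the section is
not constant, as otherwise $\cX$ would be isotrivial; so it takes all but
finitely many values. The last assertion is the theorem of Masser and Zannier
\cite{MZ} that two independent sections are simultaneously torsion only
finitely often.
\end{proof}

\begin{thm}\label{main}
An admissible Teichm\"uller curve has only finitely many accidental
crossings.
\end{thm}

The proof occupies Sections~\ref{local} to~\ref{count}. We first draw the
consequences.

\begin{thm}\label{combs}
{\bf a)} An admissible Teichm\"uller curve is a comb if and only if it has an
elliptic factor $\cE$ with $\rho(\cE)=1$.\\[1mm]
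{\bf b)} A Teichm\"uller curve in $M_2$ is a comb if and only if it is an
origami curve.\\[1mm]
{\bf c)} In each connected component of a stratum of genus $g\ge3$, the
origamis that generate combs lie in a finite union of proper affine invariant
submanifolds.
\end{thm}

\begin{proof}
a) With full monodromy, the only invariant planes are those $V_i$ that have
dimension 2. So there are finitely many elliptic factors up to isogeny, and
none is isotrivial. Now combine Theorem~\ref{main} with
Lemmas~\ref{branches} and~\ref{persistent}.\\[1mm]
b) On an origami curve in $M_2$ the complement of $H^1(E_0)$ gives an
elliptic factor. It has at most two branch points, hence $\rho=1$. The other
curves are admissible and have no elliptic factor, by
Proposition~\ref{admissible}\,b).\\[1mm]
c) The curves in Proposition~\ref{admissible}\,a) have no elliptic factor,
since $2g-2\ge4$.
\end{proof}

\noindent{\bf Remark.} In $\mathcal H^{\rm hyp}(4)$ every proper affine
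invariant submanifold is a closed orbit \cite{NW}. Hence only finitely many
of its origami curves are combs.

\section{Origamis over {\boldmath$p$}-adic fields}\label{local}

In this section $X$ is a curve of genus $g\ge2$ over $\CC_p$ with Jacobian
$J$, and $E$ is an elliptic curve over $\CC_p$ with origin $O$. We show that
the zeros of an origami differential cannot come too close to each other.

\subsection{Skeleta}

We regard $X$ and $E$ as Berkovich curves and refer to \cite{BPR,KRZ} for the
following facts. Let $\Sigma\subset X$ be the skeleton of the stable model.
Its edges correspond to annuli $\{|a|<|w|<1\}$ and have length $-\log|a|$.
Let $\delta$ be the total length of $\Sigma$. The complement of $\Sigma$ is a
disjoint union of open unit disks, each attached to one point of $\Sigma$.

The skeleton of $E$ is a point or a circle. Its complement consists of open
unit disks, which we call {\it residue disks}. Every morphism from an open
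disk to $E$ maps into one of them. Let $\omega_E$ generate the invariant
differentials of the semistable model of $E$. On a residue disk with
coordinate $T$ it equals $dT$ times a function of absolute value 1.

The stable model defines a norm on the canonical bundle of $X$ and its
powers. One has $\|du\|=1$ for a coordinate $u$ on one of the disks, and
$\|dw/w\|=1$ on the annuli. Let $\theta\ne0$ be a holomorphic section of the
$j$-th power over an open part of $\Sigma$ together with the disks attached
to it. Then $\log\|\theta\|$ is piecewise linear on $\Sigma$ with integer
slopes, and at each point $y$
\begin{equation}\label{slope}
\sum(\mbox{outgoing slopes})=
\#\{\mbox{zeros of $\theta$ in the disks at $y$}\}-j\,K(y).
\end{equation}
Here $K$ is the canonical divisor of $\Sigma$. It has degree $2g-2$, is
positive at the vertices and is zero elsewhere. In particular, for a
holomorphic form on $X$ all slopes have absolute value at most $2g-2$.

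\subsection{The leading coefficient at a zero}

If a form $\alpha$ vanishes to order $\kappa-1$ at $z$, its leading
coefficient $\lead_z(\alpha)$ is a nonzero element of the $\kappa$-th power
of the cotangent line at $z$.

\begin{prop}\label{padic}
Let $\pi:X\to E$ be a covering of degree $n$ that is branched only over $O$.
Suppose that $\pi_*\circ\iota$ is multiplication by $M\ge1$ for some
homomorphism $\iota:E\to J$. Then every zero $z$ of $\alpha=\pi^*\omega_E$
satisfies
\[-\log\|\lead_z(\alpha)\|\le(2g-2)\cdot
\min\big\{-\log|M|+(2g-2)\,\delta,\ \ (2g-1)\log n\big\}.\]
\end{prop}

\begin{proof}
Let $\varphi=-\log\|\alpha\|$, a function on $\Sigma$. We proceed in three
steps.\\[2mm]
{\bf First step:} $-\log\|\lead_z(\alpha)\|\le(2g-2)\max\varphi$.\\
Let $u$ be a coordinate with $u(z)=0$ on the disk that contains $z$, and let
$y$ be its point of attachment. The disk maps into the residue disk of $O$.
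So $\pi$ is given by a power series $T(u)$ with $|T|<1$, where $T=0$
corresponds to $O$. The number $S=\sup|T'|\le1$ equals $\|\alpha\|_y$. Let
$u_1,u_2,\dots$ be the other zeros of $T'$, with multiplicities
$\mu_i\le2g-3$.

Because $\pi$ is branched only over $O$, the series $T$ vanishes wherever
$T'$ does. Hence $T/(uT')$ is holomorphic and vanishes at every $u_i$. Its
value at $0$ is $1/\kappa$, which has absolute value at least 1, and its
supremum is at most $1/S$. Jensen's formula gives $\prod|u_i|\ge S$. Applied
to $T'$, the same formula gives
\[\|\lead_z(\alpha)\|=S\prod|u_i|^{\mu_i}\ge S^{2g-2}.\]
{\bf Second step:} $\max\varphi\le-\log|M|+(2g-2)\delta$.\\
The forms of norm at most 1 on $\Sigma$ are the invariant differentials of
the semiabelian model of $J$. Since $\iota$ extends to the semiabelian models
and $\iota^*\alpha=M\omega_E$, we have $\min\varphi\le-\log|M|$. The bound on
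the slopes gives the claim.\\[2mm]
{\bf Third step:} $\max\varphi\le(2g-1)\log n$.\\
Suppose first that a disk is attached at $y\in\Sigma$ and that $\pi(y)$ lies
on the skeleton of $E$. On this disk $\pi$ is a series $\sum_{i\ge1}a_iu^i$
with supremum 1 and at most $n$ zeros. Thus $|a_i|=1$ for some $i\le n$, and
\begin{equation}\label{top}
\varphi(y)\le-\log|i|\le\log n .
\end{equation}
Now choose a point $y$ at which $\varphi$ is maximal and which is a vertex or
a break point of $\varphi$. By (\ref{slope}), some disk at $y$ contains a
zero of $\alpha$. In view of (\ref{top}) we may assume that $\pi(y)$ lies in
a residue disk, which must then be that of $O$. Let $T$ be its coordinate as
before, and let $U\subset\Sigma$ be the open set that maps into it.

The vector field $\theta=T/dT$ is holomorphic over $U$ and vanishes at the
zeros of $\alpha$. The function $F=\log\|\theta\|=\log|T|+\varphi$ is
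nonnegative, since $\|dT\|\le|T|$ on $\Sigma$. By (\ref{slope}) with $j=-1$,
the sum of its outgoing slopes is nonnegative everywhere on $U$ and positive
at $y$. We can therefore leave $y$ along a path on which $F$ has slope at
least 1, and continue it until it reaches a boundary point $y'$ of $U$. There
$F(y')=\varphi(y')\le\log n$ by (\ref{top}). So the path has length at most
$\log n$, and $\varphi(y)\le\varphi(y')+(2g-2)\log n$.
\end{proof}

\subsection{Residues along annuli}

Let $e$ be an open annulus in $X$ with coordinate $w$. For a class
$\xi\in\HdR(X)$, represented by a form of the second kind, $\res_e(\xi)$
denotes the coefficient of $dw/w$ in its Laurent expansion.

\begin{lemma}\label{residues}
There is a linear form $r$ on $\HdR(E)$ with the following properties.\\[1mm]
{\bf a)} For every covering $\pi:X\to E$ and every annulus $e$ there is an
integer $w_e(\pi)$ such that $\res_e(\pi^*\xi)=w_e(\pi)\,r(\xi)$ for all
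$\xi\in\HdR(E)$.\\[1mm]
{\bf b)} If $\zeta\in\HdR(X)$ satisfies $\pi_*\zeta=0$, then
$\sum_e\ell_e\res_e(\pi^*\xi)\res_e(\zeta)=0$. Here $e$ runs through the
edges of $\Sigma$, and $\ell_e$ is the length of $e$.
\end{lemma}

\begin{proof}
If $E$ has good reduction, each annulus maps into a residue disk, on which
$\xi$ is exact. We then take $r=0$. Otherwise $E=\mathbb G_m/q^\ZZ$, and we
let $r(\xi)$ be the residue of the lift of $\xi$ to $\mathbb G_m$. On an
annulus, $\pi$ lifts to an invertible function, and a) holds with its winding
number $w_e(\pi)$.

An edge $e$ is mapped to the skeleton of $E$ with constant slope $w_e(\pi)$.
At a general point of this circle, $r(\pi_*\zeta)$ is the sum of the numbers
$\pm\res_e(\zeta)$ over the preimages, the sign being that of $w_e(\pi)$.
Integration over the circle gives $\sum_e\ell_ew_e(\pi)\res_e(\zeta)=0$.
\end{proof}

\section{The height of a crossing}\label{height}

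From now on $C$ is admissible. In this section we bound the height and the
number of squares of an accidental crossing $(t,\alpha)$ in terms of its
degree $D=[K(t):\QQ]$.

The letter $c$ stands for positive constants that depend only on $C$. Sums
over the places $v$ of a number field $F$ carry the weights
$[F_v:\QQ_v]/[F:\QQ]$. Let $h\ge2$ be a Weil height on $\bar C$ for $\cL$,
and let $\lambda_{\fc,v}\ge0$ be local heights for the cusp $\fc$. We put
$\Delta=D\cdot h(t)$ and call a number {\it small} if it is at most
$\Delta^c$. The stable Faltings height is denoted by $h_F$. For the Jacobian
$J$ of $X_t$ one has $h_F(J)\le c\,h(t)$.

\subsection{Choice of the covering}

We use the following estimates of Masser and W\"ustholz \cite{MW1,MW2} and
Masser \cite{Ma}.

\begin{known}\label{isogeny}
Let $A$ be an abelian variety over a number field $F$ over which all its
endomorphisms are defined. The following are bounded by a polynomial in
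$[F:\QQ]$ and $\max(1,h_F(A))$ that depends only on $\dim A$:
\begin{itemize}
\item the least degree of an isogeny from $A$ to a product of powers of
pairwise non-isogenous simple abelian varieties over $F$;
\item if $\dim A=1$, the discriminant of $\End(A)$ and the order of the
torsion subgroup of $A(F)$.
\end{itemize}
\end{known}

\begin{lemma}\label{choice}
Over a number field of degree at most $cD$ there are an elliptic curve $E$, two
coverings $\pi,\pi_1:X_t\to E$ and a homomorphism $\iota:E\to J$ such that
\begin{itemize}
\item $\alpha=\pi^*\omega_E$, and $\pi$ is branched only over $O$;
\item $\pi_*\circ\iota$ is multiplication by a small integer $M\ge1$;
\item $\deg\pi_1$ is small.
\end{itemize}
Let $k$ be the multiplicity of $E$ in $J$ up to isogeny. If $k=1$, then
$\deg\pi$ is small too.
\end{lemma}

\begin{proof}
Choose $F$ of degree at most $cD$ over which the endomorphisms of $J$ and the
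zeros of $\alpha$ are defined. Embed $X_t$ in $J$ by means of one of these
zeros. Theorem~\ref{isogeny} gives an isogeny $\Psi:J\to E^k\times B$ of
small degree, where $E$ is isogenous to the torus of the crossing and to no
factor of $B$. Note that $h_F(E)$ is small. After a further isogeny of small
degree, $R=\End(E)$ is a maximal order. Let $\psi:J\to E^k$ be the first
component of $\Psi$. There is $\iota_0:E^k\to J$ such that $\psi\iota_0$ is
multiplication by $\deg\Psi$.

Each nonzero $a\in R^k$ defines a covering $a\psi:X_t\to E$. The dual of
$\Psi$ pulls the principal polarization back to a product polarization. So
$\deg(a\psi)$ is a positive Hermitian form in $a$ whose determinant is at
most $\deg\Psi$. Minkowski's theorem provides $\pi_1$.

The form $\alpha$ is proportional to $(a\psi)^*\omega_E$ for some $a$. After
scaling $a$ by an element of $R\otimes\QQ$, the ideal generated by its
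entries has small norm; for $k=1$ we take $a=1$. This norm can be written as
$\sum a_ib_i$ with $b\in R^k$, and we put $\iota=\iota_0\circ b$. Finally,
$a\psi$ maps the zeros of $\alpha$ to torsion points of $E(F)$. Let $\pi$ be
$a\psi$ multiplied by the order of the torsion subgroup.
\end{proof}

\subsection{Metrics}

We give $\cF$ and $\Omega$ the norms of the stable model at the finite
places, and fixed continuous metrics at the infinite places. The Arakelov
degree $h_\Omega(z)$ of the line $\Omega_z$ is then a Weil height for
$\Omega$ on $\cX$. Likewise the Arakelov degree $\adeg[\beta]$ of a line
$[\beta]\subset\cF_t$ is a Weil height for the tautological bundle on
$\PP\cF$.

At an infinite place, the $L^2$-norm on $\cF_t$ and the hyperbolic norm on
$\Omega|_{X_t}$ differ from these metrics by a factor of at most
$c(1+\sum_\fc\lambda_{\fc,v}(t))$. Since the logarithm is concave, passing to
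them changes Arakelov degrees by $O(\log h(t))$. For a covering
$p:X_t\to E$ it follows that
\begin{equation}\label{line}
\adeg[p^*\omega_E]=h_F(E)-\tfrac12\log\deg p+I(p)+O(\log h(t)).
\end{equation}
Here $I(p)\ge0$ measures the divisibility of $p^*\omega_E$ at the finite
places. The second step in the proof of Proposition~\ref{padic} shows that
$I(\pi)\le\log M$.

\begin{lemma}\label{torus}
$h_F(E)\le h(t)+c\log\Delta$.
\end{lemma}

\begin{proof}
We use the filtration by orders of vanishing at the $z_i$, as in \cite{YZ}.
A nonzero form has only $2g-2$ zeros, so the map from $\cF$ to
$\bigoplus_if_*(\Omega|_{(m_i+1)z_i})$ is injective on the fibers over $C$.
The target is filtered with quotients $(z_i^*\Omega)^{\otimes j}$,
$1\le j\le m_i+1$. By (\ref{canonical}) these have height at most $h(t)+c$.
Hence $\adeg[\beta]\le h(t)+c$ for every line in $\cF_t$. Apply
(\ref{line}) to $\pi_1$.
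\end{proof}

\subsection{Distance to the cusps}

The term $\delta$ in Proposition~\ref{padic} is large when $t$ is
$p$-adically close to a cusp. We control it by Bombieri's theorem on
$G$-functions \cite{Bo}, in the form given by D\`ebes \cite{De}; see also
\cite[Ch.~VII]{An}. Its hypothesis on the differential operator holds
automatically by the theorem of the Chudnovskys \cite[Ch.~VI]{An}.

\begin{known}\label{bombieri}
Let $y_1,\dots,y_l\in K[[x]]$ be $G$-functions that are linearly independent
over $K(x)$ and whose $K(x)$-span is stable under $d/dx$. For every
$\varepsilon>0$ there is a constant $c_\varepsilon$ with the following
property. Let $F\supset K$ be a number field, $a\in F^\times$ and
$W\subset F^l$ a subspace. Then
\[\sum_v-\log|a|_v\le\Big(\frac{\dim W}{l}+\varepsilon\Big)\,
{\rm ht}(a)+c_\varepsilon .\]
Here ${\rm ht}$ is the Weil height, and $v$ runs through the places at which
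$|a|_v$ is less than $1$ and less than the radius of convergence, and
$(y_1(a),\dots,y_l(a))\in W\otimes F_v$.
\end{known}

\begin{prop}\label{cusp}
There is a finite set $P$ of primes, depending only on $C$, with the
following property. For every cusp $\fc$ that is not partial, every
$\varepsilon>0$ and every accidental crossing,
\[\sum_v\lambda_{\fc,v}(t)\le\varepsilon\,h(t)+c_\varepsilon .\]
The sum runs over all finite places if $k\ge2$, and over the finite places
not above $P$ if $k=1$.
\end{prop}

\begin{proof}
{\bf First step:} The $G$-functions.\\
Choose $x\in K(C)$ with a simple zero at $\fc$. Represent a rational section
$\xi$ of $\HdR(\cX/C)$ by a relative form with poles only along $z_1$ and
along fibers. Expanding it at a node $e$ gives a series
$\res_e(\xi)\in K((x))$. By Eisenstein's theorem this series is integral at
almost all primes and converges near $0$ at every place. There are thus
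constants $b_v$, almost all zero, with the following property. If
$\lambda_{\fc,v}(t)>b_v$, the node $e$ defines an annulus in $X_t$, and the
value of the series at $x(t)$ is the residue along it. Over $\CC$ this value
is $\xi(\gamma_e)/2\pi i$. We choose $P$ so large that, away from $P$, these
annuli are exactly the edges of the skeleton, with lengths
$-\nu_e\log|x(t)|_v$.

Let $\cO_t$ be the Zariski closure of the $G$-orbit of the tuple
$(\gamma_e/2\pi i)_e$ of linear forms on $\HdR(X_t)$. It is irreducible. We
write $(y_e)_e$ for its points.\\[2mm]
{\bf Second step:} There is a quadratic form $Q$ in the $y_e$, with algebraic
coefficients, that does not vanish on $\cO_t$ but vanishes at $(\res_e)_e$
for all places in the sum with $\lambda_{\fc,v}(t)>b_v$.\\
For $k=1$ consider the forms
\[Q=\sum_e\nu_e\,y_e(\pi^*\xi)\,y_e(\zeta),\qquad
\xi\in\HdR(E),\quad\pi_*\zeta=0 .\]
They vanish at the residues by Lemma~\ref{residues}\,b). Suppose that they
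all vanish on $\cO_t$. By (\ref{logmon}), every $G$-conjugate of $N_\fc$ then
preserves $\pi^*H^1(E)$. As $\fc$ is not partial, these conjugates span the
Lie algebra of $G$. So the crossing would be persistent.

For $k\ge2$ choose coverings $p_1,p_2:X_t\to E$ that induce a surjection
$J\to E^2$, and a basis $\xi_1,\xi_2$ of $\HdR(E)$. As $\fc$ is not partial,
some integral combination $\sum a_e\gamma_e$ is nonzero on every $V_i$. Its
$G$-orbit is Zariski dense in $H_1(X_t,\CC)$. With $y=\sum a_ey_e$, the form
\[Q=\det\big(y(p_i^*\xi_j)\big)_{i,j}\]
is therefore not zero on $\cO_t$. It vanishes at the residues by
Lemma~\ref{residues}\,a).\\[2mm]
{\bf Third step:} Conclusion.\\
The polynomial functions of degree at most $j$ on the varieties $\cO_t$ form
a flat bundle $\cV_j$ on $C$, of rank $r_j$ say. By analytic continuation,
its rational sections are identified with the $K(C)$-span of the monomials of
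degree at most $j$ in the series $\res_e(\xi)$. Choose a $K(x)$-basis
$y_1,\dots,y_l\in K[[x]]$ of this span, so that $l\ge r_j$. It satisfies the
hypotheses of Theorem~\ref{bombieri}.

Leave aside the finitely many $t$ at which one of these sections has a pole.
At a place as in the second step, the numbers $y_i(x(t))$ arise by applying a
linear form on the fiber $\cV_{j,t}$ to the values of the basis. This form
kills $Q\cdot\cV_{j-2,t}$, which has dimension $r_{j-2}$ because $\cO_t$ is
irreducible. So the vector of values lies in a subspace $W$ of dimension at
most $r_j-r_{j-2}$ that is defined over $\bar\QQ$ and independent of $v$.
Since $r_j$ is a polynomial in $j$ for large $j$, the quotient $\dim W/l$
tends to $0$. As ${\rm ht}(x(t))\le c\,h(t)$, Theorem~\ref{bombieri} gives
the claim.
\end{proof}

\subsection{The height bound}

\begin{thm}\label{bound}
Let $(t,\alpha)$ be an accidental crossing of degree $D$ on an admissible
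curve. Then the heights of $t$, of $[\alpha]\in\PP\cF$ and of the zeros of
$\alpha$ are at most $c\log2D$. Moreover, $\alpha$ comes from an origami with
at most $(2D)^c$ squares.
\end{thm}

\begin{proof}
Let $z$ be a zero of $\alpha$ of order $\kappa-1$. The map
$\omega_E\mapsto\lead_z(\pi^*\omega_E)$ is an isomorphism $\Lambda$ from the
cotangent line of $E$ to $\Omega_z^{\otimes\kappa}$. By the product formula,
\begin{equation}\label{product}
\kappa\,h_\Omega(z)=h_F(E)-\sum_v\log\|\Lambda\|_v+O(1).
\end{equation}

At an infinite place give $E$ area 1, and let $\tau_v$ be its period in the
standard fundamental domain. The disk of radius
$r=\frac12(\im\tau_v)^{-1/2}$ around $O$ is embedded. The component of its
preimage that contains $z$ is a unit disk on which $\pi$ is
$u\mapsto ru^\kappa$. By the Schwarz lemma, $\Lambda$ has norm at least $r/c$
for the hyperbolic metric. Since $\sum_v\im\tau_v\le c\max(1,h_F(E))$, the
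infinite places contribute at most $c\log\Delta$ to (\ref{product}).

At the finite places we apply Proposition~\ref{padic}. If $k=1$, we use its
second bound above $P$; these places contribute at most $c\log\Delta$,
because $\deg\pi$ is small. At all other places we use the first bound. The
length of the skeleton is the local height of $X_t$ for the boundary of
$\bar M_g$. It equals $\sum_\fc\delta_\fc\lambda_{\fc,v}(t)$ up to errors of
bounded sum. Summed over $v$, the partial cusps contribute at most
$(\mu(C)+\varepsilon)h(t)+c_\varepsilon$ to it. The other cusps are covered
by Proposition~\ref{cusp}. Together with Lemma~\ref{torus} we find, for every
$\varepsilon>0$,
\begin{equation}\label{upper}
\kappa\,h_\Omega(z)\le\big(1+(2g-2)^2\mu(C)+\varepsilon\big)\,h(t)
+c_\varepsilon\log\Delta .
\end{equation}

For the lower bound we use (\ref{canonical}). If some zero $z$ of $\alpha$
lies on none of the sections $z_i$, then $h_\Omega(z)\ge h(t)-c$ and
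$\kappa\ge2$. Otherwise, as $\alpha$ is not proportional to $\omega_t$, it
vanishes to order greater than $m_i$ at some $z=z_i(t)$. Then $m_i+1\le2g-2$,
$\kappa\ge m_i+2$ and $h_\Omega(z)\ge h(t)/(m_i+1)-c$. In both cases
\[\kappa\,h_\Omega(z)\ge\Big(1+\frac1{2g-2}\Big)h(t)-c .\]
Since $\mu(C)<(2g-2)^{-3}$, comparison with (\ref{upper}) gives
$h(t)\le c\log\Delta$, and hence $h(t)\le c\log2D$.

Now (\ref{upper}) bounds the heights of all zeros of $\alpha$, because
$\Omega$ is relatively ample. The point $[\alpha]$ is an algebraic function
of its zeros, so its height obeys a bound of the same kind. Finally,
(\ref{line}) for $p=\pi$ gives $\log\deg\pi\le c\log2D$.
\end{proof}

\section{Finiteness of the accidental crossings}\label{count}

In this section we prove Theorem~\ref{main}. Crossings give rational points
on a transcendental set, and by Theorem~\ref{bound} a crossing of large
degree would give too many of them.

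\subsection{Crossings as rational planes}

Consider the triples $s$ that consist of a point $t\in C$, a line
$[\alpha]\subset\cF_t$ and an ordering of the set $Z$ of zeros of $\alpha$.
They form finitely many smooth affine varieties $S$ over $K$, on each of
which the orders of the zeros are constant and $\alpha$ can be chosen as a
regular section. The groups $H^1(X_t,Z)$ form an admissible variation of
mixed Hodge structures on $S$. Let $l$ be its rank.

Decompose $S(\CC)$ into finitely many semialgebraic cells $U$, and fix a flat
integral basis on each. The relative periods of $\alpha$ give a map
$p:U\to\CC^l$, which is definable in $\RR_{\rm an,exp}$ \cite{BM}. The
Gauss--Manin connection is regular, so $|p|$ is bounded by a polynomial in
the size of the coordinates of $s$. The same holds for the inverse of the
area of $\alpha$. Let $\Pi(s)\subset\RR^l$ be the plane spanned by $\re p(s)$
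and $\im p(s)$. If $\alpha$ comes from an origami with $n$ squares, then
$\Pi(s)$ is rational, with integral Pl\"ucker coordinates
\begin{equation}\label{plucker}
n\cdot\im(\bar p_ip_j)/{\rm area}(\alpha).
\end{equation}

We need the counting theorem of Pila and Wilkie in the version of
\cite[Cor.~7.2]{HP}, and the Ax--Schanuel theorem of Bakker and Tsimerman
\cite[Thm.~1.1]{BT}.

\begin{known}\label{counting}
Let $A\subset\RR^a\times\RR^b$ be definable in $\RR_{\rm an,exp}$ and let
$\varepsilon>0$. There is $c_\varepsilon$ with the following property. Let
$A_0\subset A$ consist of points whose first component is rational of
multiplicative height at most $H$, and suppose that the second component
takes more than $c_\varepsilon H^\varepsilon$ values on $A_0$. Then there is
a continuous path $[0,1]\to A$, analytic on $(0,1)$, whose first component is
semialgebraic and whose second component is not constant and starts at one of
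these values.
\end{known}

\begin{known}\label{ax}
Consider an admissible variation of graded polarizable integral mixed Hodge
structures on a smooth irreducible variety $S'$. Let $G'$ be the identity
component of its algebraic monodromy group. The Zariski closure $\cP$ of the
graph of a local flat frame is $G'$-invariant and has dimension
$\dim S'+\dim G'$. If an analytic curve in this graph has Zariski dense image
in $S'$, then its Zariski closure has dimension at least $\dim G'+1$.
\end{known}

\subsection{Algebraic paths of planes}

For an irreducible subvariety $S'\subset S$, let $Y\subset\PP^{l-1}$ be the
Zariski closure of the local image of $S'$ under the relative periods. Define
$Y_0\subset\PP^{2g-1}$ in the same way by the absolute periods.

\begin{lemma}\label{moving}
If the general fiber of $S'\to C$ over its image has positive dimension, then
$\dim Y>\dim Y_0$.
\end{lemma}

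\begin{proof}
Suppose not. Take a general algebraic curve $a\mapsto\alpha(a)$ in a general
fiber. Along it the Riemann surface is fixed, so the absolute periods are
algebraic functions of $a$. By assumption, so is
$\int_{z'(a)}^{z(a)}\alpha(a)$ for any two zeros $z,z'$. Differentiation
produces only algebraic boundary terms, so the same holds for the integrals
of all derivatives $\alpha^{(j)}(a)$. A fixed member $\beta$ of the family is
a combination of these derivatives with algebraic coefficients. Hence
$\int_{z'(a)}^{z(a)}\beta$ is algebraic. It is also the integral of a
holomorphic form on a compact Riemann surface, and is therefore constant.

By Abel's theorem, the sum of the $\int^{z(a)}\beta$ over all zeros, counted
with multiplicity, is constant too. So each of these integrals is constant.
Then the zeros do not move and $[\alpha(a)]$ is constant, a contradiction.
\end{proof}

\begin{prop}\label{nopath}
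Let $s:[0,1]\to U$ be a nonconstant continuous path, analytic on $(0,1)$, such
that $\Pi\circ s$ is semialgebraic. Then $s(0)$ is not an accidental
crossing.
\end{prop}

\begin{proof}
The Zariski closure $S'$ of the path is irreducible. Apply Theorem~\ref{ax}
to its smooth locus and to the complexified path. The Zariski closure of the
lifted path has codimension at most $\dim S'-1$ in $\cP$. Evaluation on
$\alpha$ is a dominant $G'$-equivariant map $\cP\to Y$. Its fibers have the
generic dimension over a dense open subset of $S'$. So the periods along the
path have a Zariski closure of codimension at most $\dim S'-1$ in $Y$.

On the other hand, these periods lie on the lines $\PP(\Pi(s)\otimes\CC)$,
which belong to an irreducible algebraic family of dimension at most one.
Therefore
\begin{equation}\label{dimension}
\dim Y\le\dim S'+1,
\end{equation}
and in case of equality $Y$ contains these lines.\\[2mm]
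{\it Case 1:} $S'$ lies over a single point $t$.\\
Then $Y_0$ lies in $\PP H^{1,0}(X_t)$ and has the same dimension as $S'$. By
Lemma~\ref{moving}, equality holds in (\ref{dimension}). So $Y_0$ contains
$[\bar\alpha]$, which is absurd.\\[2mm]
{\it Case 2:} $S'$ dominates $C$.\\
Then $G'$ acts on absolute cohomology through all of $G=\prod\Sp(V_i)$. Let
$V$ be the smallest sum of $V_i$'s whose complexification contains $\alpha$
everywhere on $S'$, and let $2b=\dim V$. A vector with nonzero component in
each summand has an open orbit, so $\dim Y_0=2b-1$. The holomorphic part of
$V$ has dimension $b$, so $\dim S'\le1+(b-1)$.

If $s(0)$ is an accidental crossing, then $b\ge2$. Now (\ref{dimension})
gives
\[2b-1=\dim Y_0\le\dim Y\le\dim S'+1\le b+1 .\]
Thus $b=\dim S'=2$ and $\dim Y=\dim Y_0$. This contradicts
Lemma~\ref{moving}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that the finitely many elliptic factors of $C$ are defined over
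$K$. Let $s\in S(\bar\QQ)$ be an accidental crossing of degree $D$. It has at
least $D/[K:\QQ]$ conjugates over $K$, and all are accidental crossings with
the same number of squares. By Theorem~\ref{bound}, at least half of them
have coordinates of absolute value at most $(2D)^c$. By (\ref{plucker}) their
planes $\Pi$ have multiplicative height at most $(2D)^c$, and at least $D/c$
of them lie in one cell $U$.

If $D$ were large, Theorem~\ref{counting}, applied to the graph of $\Pi$ in
an affine chart, would give a path that is excluded by
Proposition~\ref{nopath}. Hence $D$ is bounded. By Lemma~\ref{choice} and
Theorem~\ref{bound}, the accidental crossings then have bounded degree and
bounded height. By Northcott's theorem there are only finitely many.
\end{proof}

\end{document}
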